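\documentclass[11pt]{amsart}
\usepackage[hmargin=2.5cm,vmargin=2cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,bm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Zz}{\mathbb Z}\newcommand{\Qz}{\mathbb Q}
\newcommand{\Rz}{\mathbb R}\newcommand{\Nz}{\mathbb N}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
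\newcommand{\cZ}{\mathcal Z}
\newcommand{\sA}{\mathscr A}\newcommand{\sS}{\mathscr S}
\newcommand{\p}{\mathfrak p}\newcommand{\acts}{\curvearrowright}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\M}{\mathrm M}\newcommand{\Alt}{\mathrm{Alt}}

\begin{document}

\title[Algebraic actions and property (T)]{Algebraic actions and property (T):\\ a local--global principle for topological full groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the simple topological full groups arising from algebraic actions on $\Zz^n$ have Kazhdan's property (T). We treat all exact actions with a cofinal central element, in particular all exact actions of finitely generated Abelian monoids. Apart from finite generation, the only obstructions are explicit linear conditions, one at each place of $\Qz$. For the $ax+b$-groupoid attached to a number field and a finite set of primes, property (T) holds precisely when the set contains at least two primes and the field has at least two Archimedean places.
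\end{abstract}

\maketitle

\section{Introduction}

This paper decides property (T) for topological full groups of the groupoids which Bruce and Li attach to algebraic actions \cite{BL1,BL2}. We begin with the case of number fields. Let $K$ be a number field with ring of integers $R$, let $\cP$ be a finite non-empty set of primes of $R$, and let $R_\cP\subseteq K$ be the ring of $\cP$-integers. The group $R_\cP\rtimes R_\cP^*$ acts partially on $\prod_{\p\in\cP}R_\p$. Denote the resulting groupoid by $\cG_{K,\cP}$. The commutator subgroup $\bm D(\cG_{K,\cP})$ of its topological full group $\bm F(\cG_{K,\cP})$ is infinite, simple and finitely generated.

\begin{theorem*}[Theorem~\ref{thm:NT}]
The group $\bm D(\cG_{K,\cP})$ has property \textup{(T)} if and only if $\#\cP\geq2$ and $K$ has at least two Archimedean places.
\end{theorem*}

The groupoid comes from a metabelian group, so property (T) is not inherited from a group of matrices. The Archimedean places enter the answer although the unit space involves only finite ones.

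We mention two applications. The first concerns the groupoid $\cG_K=(K\rtimes K^*)\ltimes\prod_\p R_\p$, whose full group was shown in \cite{BL2} to determine $K$.

\begin{corollary*}[Corollary~\ref{cor:union}]
The group $\bm D(\cG_K)$ is a directed union of Kazhdan groups if and only if $K$ is neither $\Qz$ nor imaginary quadratic.
\end{corollary*}

The second sharpens the dynamical Neukirch--Uchida theorem of \cite{BL2}, whose groups are not finitely generated.

\begin{corollary*}[Corollary~\ref{cor:NU}]
To every number field $K$ one can canonically attach a finitely generated simple Kazhdan group, of the form $\bm D(\cG)$, which determines $K$ up to isomorphism.
\end{corollary*}

\subsection*{Context}
Topological full groups are one of the main sources of finitely generated simple groups \cite{Mat,Nek}. The oldest example, Thompson's group $V$, acts properly on a Hilbert space \cite{Far}. In the opposite direction, Fournier-Facio, Sauer and Schesler recently proved that the Brin--Thompson group $nV$ has property (T) for all sufficiently large $n$ \cite{FSS}. This is the closest earlier result known to us. We do not use it.

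\subsection*{Algebraic actions}
Bruce and Li showed that the groupoid $\cG_\sigma$ of an algebraic action $\sigma\colon S\acts A$ remembers much of $\sigma$, and they singled out the properties of its full group as a natural next subject \cite{BL2}. Since then, homology has been computed by Bruce, Kubota and Takeishi \cite{BKT}, and the outer automorphism group of $\bm F(\cG_K)$ by Bruce and Takeishi \cite{BT}. We show that property (T) can be read off from the linear algebra of $\sigma$, one place at a time.

\subsection*{Results}
Let $S$ be a monoid of integer $n\times n$ matrices with non-zero determinant, and let $\sigma$ be its action on $A=\Zz^n$. Let $\sS\subseteq\GL_n(\Qz)$ be the group generated by $S$, and put $N(s)=|\det s|$. We assume that $\sigma$ has a \emph{cofinal central element}:
\begin{equation}\label{Z}\tag{Z}
\text{there is a central $z\in S$ with $N(z)>1$ such that every $sA$, $s\in S$, contains some $z^kA$.}
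\end{equation}
We also assume that $\sigma$ is \emph{exact}, which under \eqref{Z} means $\bigcap_kz^kA=\{0\}$. Condition \eqref{Z} holds for every non-automorphic action of a finitely generated Abelian monoid: take for $z$ the product of the generators. It also holds if $S$ contains a scalar $m\geq 2$ divisible by all primes which divide some $N(s)$.

\begin{definition*}
The action $\sigma$ is \emph{resonant at $\infty$} if there are a non-zero $\sS$-equivariant quotient $W$ of $\Rz^n$, a norm on $W$ and $\kappa\in(0,2]$ such that
\[
\|sw\|^\kappa=N(s)\|w\|^\kappa\qquad(s\in\sS,\ w\in W).
\]
It is \emph{resonant at a prime $p$} if there are a non-zero $\sS$-invariant subspace $W$ of $\Qz_p^n$, a norm on $W$ and $\kappa>0$ such that
\[
\|sw\|^\kappa=N(s)^{-1}\|w\|^\kappa\qquad(s\in\sS,\ w\in W).
\]
\end{definition*}

\begin{thm}\label{thm:A}
Let $\sigma\colon S\acts\Zz^n$ be exact and satisfy \eqref{Z}. The simple group $\bm D(\cG_\sigma)$ has property \textup{(T)} if and only if $\sS$ is finitely generated and $\sigma$ is resonant at no place of $\Qz$.
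\end{thm}

For Abelian $S$, resonance is a condition on eigenvalues (Lemma~\ref{lem:eigen}). For instance, if $S$ is generated by the scalars $2$ and $3$, then $\bm D(\cG_\sigma)$ has property (T) exactly when $n\geq3$. Theorem~\ref{thm:A} also applies to non-commutative monoids, such as those coming from matrix rings. We do not treat actions without \eqref{Z}.

The positive half of Theorem~\ref{thm:A} rests on a criterion valid for general groupoids. Write $\bm A(\cG)$ for Nekrashevych's alternating full group and $\cR_m$ for the full equivalence relation on $m$ points. Local cocycles are defined in \S\,\ref{s:local}.

\begin{thm}[see Theorem~\ref{thm:criterion}]\label{thm:B}
Let $\cG$ be a minimal, effective, expansive ample groupoid with Cantor unit space. If every local cocycle for $\cG$ is inner, then $\bm A(\cG\times\cR_m)$ has property \textup{(T)} for all sufficiently large $m$.
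\end{thm}

The proof of Theorem~\ref{thm:B} takes a limit of harmonic cocycles as $m\to\infty$. The idea of such a limit comes from Nitsche's work on $\mathrm{Aut}(F_m)$ \cite{Nit}, and sorting pairs of generators by their overlap goes back to Kaluba, Kielak and Nowak \cite{KKN}. Lemma~\ref{lem:Q} adapts an argument from Olshanski's theory of the infinite symmetric group \cite{Ols}. For an algebraic action, we show that a local cocycle which is not inner produces an unbounded length function on $\Rz^n$ or on the dual of a $p$-adic space. This function is almost homogeneous under $S$, which forces resonance. Conversely, each resonance gives an explicit unbounded action on a Hilbert space. At finite places, this action generalizes Farley's \cite{Far}.

\section{Preliminaries}

\subsection{Full groups}\label{ss:full}
Let $\cG$ be a minimal effective ample groupoid with Cantor unit space $X$. Put $\Nz=\{1,2,\dots\}$, $[m]=\{1,\dots,m\}$, $Y=X\times\Nz$ and $X_I=X\times I$ for $I\subseteq\Nz$. We call the sets $X_i=X\times\{i\}$ \emph{sheets} and identify $X$ with $X_1$. By a \emph{bisection} we mean a compact open bisection of the product of $\cG$ with the full equivalence relation on $\Nz$. We view it as a homeomorphism $u\colon B\to B'$ between compact open subsets of $Y$.

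Given bisections $u\colon B\to B'$ and $v\colon B'\to B''$ with $B,B',B''$ disjoint, the homeomorphism $u\sqcup v\sqcup(vu)^{-1}$, extended by the identity, is called a \emph{$3$-cycle}. For open $U\subseteq Y$, let $\bm A(U)$ be the group generated by the $3$-cycles supported in $U$. Put
\[
\Gamma=\bm A(Y),\qquad \Gamma_I=\bm A(X_I).
\]
Thus $\Gamma_{[m]}=\bm A(\cG\times\cR_m)$. The group $\Alt(\Nz)$ of even finitary permutations of the sheets lies in $\Gamma$.

The groupoid $\cG$ is \emph{expansive} if there are finitely many compact open bisections of $\cG$ such that the products of these and their inverses form a basis for its topology. This property passes to $\cG\times\cR_m$. By \cite[Theorems~1.1 and~1.2]{Nek}, $\bm A(\cG)$ is simple, and it is finitely generated if $\cG$ is expansive. In particular, every $\bm A(U)$ is a directed union of perfect groups, so it is perfect. If $\cG$ is purely infinite, then $\bm A(\cG)=\bm D(\cG)$, since the latter group is simple \cite[Theorem~4.16]{Mat}.

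\begin{lemma}\label{lem:full}
\begin{enumerate}[\upshape(i)]
\item If $\#J\geq3$, then $\Gamma_J$ is generated by the groups $\Gamma_I$ with $I\subseteq J$ and $\#I=3$.
\item A bisection $u\colon B\to B'$ with $B\cup B'\subseteq X_J$, $J$ finite, extends to an element of $\Gamma_{J'}$ whenever $J'\supseteq J$ and $\#J'\geq3\#J$.
\item The pointwise stabilizer $\Gamma^B$ in $\Gamma$ of a compact open set $B$ equals $\bm A(Y\setminus B)$. In particular, it is perfect.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): Subdivide a $3$-cycle into $3$-cycles each of whose three pieces lies in a single sheet.

(ii): Let $C,C'$ be disjoint copies of $B$ in $X_{J'\setminus J}$. Apply first the $3$-cycle $B\to C\to C'$, and then a $3$-cycle $C\to B'\to C'$ whose first map is induced by $u$.

(iii): Let $g\in\Gamma^B$. Choose a finite $J$ with $g\in\Gamma_J$ and $B\subseteq X_J$, and put $C=X_J\setminus B$. Let $\tau$ be a $3$-cycle moving $C$ to its copies in two further disjoint blocks of sheets $X_{J'}$ and $X_{J''}$. Then $g'=\tau g\tau^{-1}$ is the copy of $g$ in $\Gamma_{J'}$, so $g'\in\bm A(Y\setminus B)$. Both $\tau$ and $g\tau g^{-1}$ are $3$-cycles supported in $Y\setminus B$, and $g=(g\tau g^{-1})\tau^{-1}g'$.
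\end{proof}

\subsection{Standing assumptions on algebraic actions}\label{ss:standing}
Let $\sigma\colon S\acts A=\Zz^n$ be exact and satisfy \eqref{Z}. For each $s\in\sS$, the matrix $z^ks$ is integral for large $k$. The subgroups $z^kA$ are cofinal among the constructible subgroups of \cite{BL1}, so the unit space of $\cG_\sigma$ is $X=\varprojlim_k A/z^kA$.

Let $V_p\subseteq\Qz_p^n$ be the sum of the generalized eigenspaces of $z$ whose eigenvalues have absolute value less than $1$. It is $\sS$-invariant, and it vanishes unless $p\mid N(z)$. By the Fitting decomposition of $\Zz_p^n$, the group $X$ is a compact open subgroup of $V_f=\prod_pV_p$. The group $\sA=\bigcup_kz^{-k}A$ embeds densely in $V_f$, with $\sA\cap X=A$. The groupoid $\cG_\sigma$ of \cite{BL1,BL2} is the reduction to $X$ of $(\sA\rtimes\sS)\ltimes V_f$. Let $\mu$ be the Haar measure on $V_f$ with $\mu(X)=1$. Then $\mu(sB)=N(s)^{-1}\mu(B)$ for $s\in\sS$.

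Replacing $S$ by $\sS\cap\M_n(\Zz)$ affects neither our assumptions nor the groupoid, so we assume $S=\sS\cap\M_n(\Zz)$. An element of $\sA\rtimes\sS$ then maps $X$ into $X$ if and only if it lies in $A\rtimes S$.

Fix three distinct cosets $B_0,B_1,B_2$ of $z^2X$ in $X$. If $u$ is a bisection from a subset $C\subseteq B_0$ into $B_1$, let $g_u$ be a $3$-cycle which extends $u$ and whose third piece is a translate of $C$ in $B_2$.

\begin{lemma}\label{lem:groupoid}
The groupoid $\cG_\sigma$ is effective, minimal and purely infinite. If $\sS$ is finitely generated, then $\cG_\sigma$ is expansive. Otherwise $\bm D(\cG_\sigma)$ is not finitely generated.
\end{lemma}

\begin{proof}
An affine map which is the identity on a non-empty open subset of $X$ fixes a coset of some $z^kA$ pointwise, so it is trivial. This gives effectiveness. Minimality holds as $A$ is dense in $X$. Every non-empty open set contains two cosets of some $z^kX$, and each is the image of $X$ under an element of $A\rtimes S$. This gives pure infiniteness.

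A bisection $u$ of $\cG_\sigma$ is affine on each coset $qX$ in its source, where $q=(a,z^k)$ and $k$ is large. Then $q'=uq$ lies in $A\rtimes S$. So the bisections $q'q^{-1}$ with $q,q'\in A\rtimes S$ form a basis for the topology. If $\sS$ is finitely generated, choose a finite set $S_0\subseteq S$ containing $z$ such that $S_0\cup\{z^{-1}\}$ generates $\sS$ as a monoid. Every $s\in S$ equals $z^{-k}s_1\cdots s_l$ with $s_i\in S_0$, and this identity holds for the bisections too. Hence $S_0$ and a basis of $A$ witness expansiveness.

Finally, the linear parts of the germs of a finitely generated subgroup of $\bm F(\cG_\sigma)$ lie in a finitely generated subgroup of $\sS$, while every $s\in S$ is the linear part of a germ of some $g_u$.
\end{proof}

\subsection{Property (T)}\label{ss:T}
Hilbert spaces are real and representations are orthogonal. We write $g\xi$ for the linear action. A \emph{cocycle} satisfies $b(gh)=b(g)+gb(h)$, and it defines the affine action $g\cdot\xi=g\xi+b(g)$. This action has a fixed point if $b$ is bounded. We use the following facts.
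\begin{enumerate}[(T1)]
\item A discrete Kazhdan group is finitely generated, and every conditionally negative definite function on it is bounded \cite{BHV}.
\item For $0<\kappa\leq2$, the kernel $\|x-y\|^\kappa$ on a Euclidean space is conditionally negative definite (Schoenberg; see \cite{BHV}). Hence so is $\int\|f-f'\|^\kappa$ on any set of functions on which it is finite.
\item Let $\nu$ be a finitely supported symmetric probability measure on a group whose support generates the group. If the group does not have property (T), then some representation admits a non-zero cocycle $b$ with $\sum_g\nu(g)b(g)=0$. This is due to Mok, Korevaar--Schoen and Shalom; see \cite[Theorem~6.1]{Sha} and \cite{Oza}.
\end{enumerate}

\section{From harmonic cocycles to local cocycles}\label{s:local}

We work in the setting of \S\,\ref{ss:full}. Let $\cH$ be a representation of $\Gamma$ without non-zero invariant vectors. For compact open $B\subseteq Y$, let $\cH_B$ be the space of $\Gamma^B$-invariant vectors, and let $Q_B$ be the orthogonal projection onto it. Then $Q_\emptyset=0$ and $gQ_B=Q_{gB}\,g$ for $g\in\Gamma$. Moreover, $Q_Bg=Q_B$ for $g\in\Gamma^B$.

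\begin{lemma}\label{lem:Q}
We have $Q_BQ_C=Q_{B\cap C}$. In particular, $\cH_B\perp\cH_C$ if $B\cap C=\emptyset$.
\end{lemma}

\begin{proof}
Let $\xi\in\cH_C$. Choose $3$-cycles $g_k\in\Gamma^B$ which move $C\setminus B$ into sheets of index greater than $k$, and let $\zeta$ be a weak cluster point of $(g_k\xi)$. Any $h\in\Gamma^{B\cap C}$ is supported in finitely many sheets. For large $k$ it therefore fixes $g_kC$ pointwise, and so it fixes $g_k\xi$. Hence $\zeta\in\cH_{B\cap C}\subseteq\cH_B$. As $Q_Bg_k\xi=Q_B\xi$, we get $Q_B\xi=\zeta\in\cH_{B\cap C}$. Thus $Q_BQ_C=Q_{B\cap C}Q_BQ_C=Q_{B\cap C}$.
\end{proof}

\subsection{Local cocycles}

\begin{definition}
A \emph{local cocycle} for $\cG$ is a cocycle $b\colon\Gamma\to\cH$, with $\cH$ as above, which vanishes on $\Alt(\Nz)$ and satisfies $b(\Gamma_J)\subseteq\cH_{X_J}$ for all finite $J$ with $\#J\geq3$.
\end{definition}

Fix a local cocycle $b$. Given a bisection $u\colon B\to B'$, extend it to $g\in\Gamma$ and define a surjective affine isometry
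\[
\alpha_u\colon\cH_B\to\cH_{B'},\qquad\alpha_u(\xi)=g\xi+Q_{B'}b(g).
\]
We call two subsets of $Y$ \emph{separated} if no sheet meets both. A \emph{separated union} of bisections is a union in which the sources are pairwise separated, and so are the ranges.

\begin{lemma}\label{lem:alpha}
The map $\alpha_u$ does not depend on $g$, and the following hold.
\begin{enumerate}[\upshape(i)]
\item If the range of $u$ is the source of $v$, then $\alpha_{vu}=\alpha_v\alpha_u$.
\item If $C\subseteq B$ is compact open, then $Q_{uC}\,\alpha_u=\alpha_{u|_C}Q_C$ on $\cH_B$.
\item If $u$ is a restriction of $f\in\Alt(\Nz)$, then $\alpha_u(\xi)=f\xi$.
\item For a separated union of $u_1\colon C_1\to C_1'$ and $u_2\colon C_2\to C_2'$, and for $\xi_i\in\cH_{C_i}$, we have $\alpha_{u_1\sqcup u_2}(\xi_1+\xi_2)=\alpha_{u_1}(\xi_1)+\alpha_{u_2}(\xi_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $h\mapsto Q_Bb(h)$ is a homomorphism on the perfect group $\Gamma^B$, so it vanishes there. Hence $Q_{B'}b(gh)=Q_{B'}b(g)+gQ_Bb(h)=Q_{B'}b(g)$ for $h\in\Gamma^B$. This shows independence of $g$. The identity $\alpha_u(Q_B\xi)=Q_{B'}(g\cdot\xi)$, valid for all $\xi\in\cH$, gives (i) and (ii). Part (iii) is immediate.

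For (iv), use (i) and (iii) to move the ranges to unused sheets. Then there are disjoint finite sets $J_1,J_2$ with $C_i\cup C_i'\subseteq X_{J_i}$. Enlarging them, we can extend $u_i$ to $g_i\in\Gamma_{J_i}$. Now $g_1g_2$ extends $u_1\sqcup u_2$, and $b(g_1g_2)=b(g_1)+b(g_2)$ by locality. Lemma~\ref{lem:Q} gives $Q_{C_1'\cup C_2'}b(g_i)=Q_{C_i'}b(g_i)$, and (iv) follows.
\end{proof}

For $\eta\in\cH_{X_1}$, put $\eta_i=f\eta$, where $f\in\Alt(\Nz)$ is any permutation with $f(1)=i$. For compact open $B$, put $\eta_B=\sum_iQ_B\eta_i$, which is a finite sum. Let
\[
\cZ(\eta)=\{u\colon B\to B'\ :\ \alpha_u(\eta_B)=\eta_{B'}\}.
\]
By Lemma~\ref{lem:alpha}, $\cZ(\eta)$ contains the restrictions of permutations of sheets. It is closed under inverses, restrictions, compositions and separated unions.

\begin{definition}
The local cocycle $b$ is \emph{inner} if $\cZ(\eta)$ contains all bisections for some $\eta\in\cH_{X_1}$.
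\end{definition}

\subsection{Conclusion: The criterion}

\begin{theorem}\label{thm:criterion}
Suppose that $\cG$ is expansive and that every local cocycle for $\cG$ is inner. Then $\Gamma_{[m]}$ has property \textup{(T)} for all sufficiently large $m$.
\end{theorem}

\begin{proof}
Choose a finite symmetric generating set $F$ of $\Gamma_{[3]}$ which is invariant under conjugation by all permutations of the three sheets. In this proof, $I$ and $J$ denote three-element subsets of $\Nz$, and $F_I\subseteq\Gamma_I$ is the copy of $F$. The sets $F_I$ with $I\subseteq[m]$ generate $\Gamma_{[m]}$.

Suppose that the conclusion fails for infinitely many $m\geq8$. For each such $m$, (T3) provides a non-zero cocycle $b_m$ of $\Gamma_{[m]}$ with
\begin{equation}\label{e:harm}
\sum_{I\subseteq[m]}\xi^m_I=0,\qquad\text{where }\ \xi^m_I=\sum_{g\in F_I}b_m(g).
\end{equation}
For $f\in\Alt(m)$ we have $b_m(fgf^{-1})=(1-fgf^{-1})b_m(f)+fb_m(g)$. Summing over all $I$ and all $g\in F_I$ gives $\sum_I\sum_{g\in F_I}(1-g)b_m(f)=0$. So $b_m(f)$ is an invariant vector. Then $b_m$ is a homomorphism on the finite group $\Alt(m)$, and it vanishes there.

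Consequently $fb_m(g)=b_m(fgf^{-1})$ and $f\xi^m_I=\xi^m_{fI}$. We can therefore normalize $b_m$ so that
\begin{equation}\label{e:norm}
\sum_{g\in F_I}\|b_m(g)\|^2=1\qquad\text{for all }I\subseteq[m].
\end{equation}
The number $a_j^m=\langle\xi^m_I,\xi^m_J\rangle$ depends only on $j=\#(I\cap J)$, and $|a_j^m|\leq\#F$.

If $g$ and $h$ commute, then $(1-g)b_m(h)=(1-h)b_m(g)$. Also $(1-g^{-1})b_m(g)=b_m(g)+b_m(g^{-1})$. Hence
\begin{align*}
\|(1-g)b_m(h)\|^2&=\langle(1-g)b_m(h),(1-h)b_m(g)\rangle\\
&=\langle b_m(h)+b_m(h^{-1}),\,b_m(g)+b_m(g^{-1})\rangle.
\end{align*}
For disjoint $I$ and $J$, this gives
\begin{equation}\label{e:a0}
\sum_{g\in F_I,\,h\in F_J}\|(1-g)b_m(h)\|^2=4a_0^m.
\end{equation}
In particular, $a_0^m\geq0$. Pairing \eqref{e:harm} with a fixed $\xi_I^m$ yields
\[
\binom{m-3}{3}a_0^m+3\binom{m-3}{2}a_1^m+3(m-3)a_2^m+a_3^m=0.
\]
It follows that $a_0^m\to0$ and $\limsup a_1^m\leq0$.

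By \eqref{e:norm}, the sequence $\|b_m(g)\|$ is bounded for each $g\in\Gamma$. So $(b_m)$ defines a cocycle $b$ of $\Gamma$ in the ultraproduct of the representations along a free ultrafilter. Its component in the invariant vectors is a homomorphism on a perfect group, and therefore zero. We may thus discard the invariant vectors.

The cocycle $b$ vanishes on $\Alt(\Nz)$. By \eqref{e:a0}, the vector $b(h)$ for $h\in F_J$ is fixed by every $\Gamma_I$ with $I\cap J=\emptyset$. By Lemma~\ref{lem:full}, it lies in $\cH_{X_J}$. The cocycle identity and Lemma~\ref{lem:full}(i) now show that $b$ is local.

Put $\xi_I=\sum_{g\in F_I}b(g)\in\cH_{X_I}$, and let $I\cap J=\{i\}$. We have $\xi_J=f\xi_I$ for some $f\in\Alt(\Nz)$ fixing $i$, so $Q_{X_i}\xi_J=Q_{X_i}\xi_I$. By Lemma~\ref{lem:Q},
\[
0\geq\langle\xi_I,\xi_J\rangle=\langle Q_{X_i}\xi_I,Q_{X_i}\xi_J\rangle=\|Q_{X_i}\xi_I\|^2.
\]
Thus $\xi_I$ is orthogonal to $\cH_{X_i}$ for all $i\in I$.

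By hypothesis, $b$ is inner. So there is $\eta$ such that $b(g)=(1-g)\sum_{i\in I}\eta_i$ for $g\in\Gamma_I$. Using \eqref{e:norm}, we obtain
\[
1=\sum_{g\in F_I}\Big\langle b(g),(1-g)\sum_{i\in I}\eta_i\Big\rangle=2\sum_{i\in I}\langle\xi_I,\eta_i\rangle=0,
\]
a contradiction.
\end{proof}

\section{Algebraic actions on $\Zz^n$}

In this section, $\sigma$ is as in \S\,\ref{ss:standing} and $\cG=\cG_\sigma$.

\subsection{Almost homogeneous length functions}
The following lemma will be used at all places.

\begin{lemma}\label{lem:length}
Let $V$ be a finite-dimensional representation of $\sS$ over $\Rz$ or $\Qz_p$. Let $\psi\colon V\to[0,\infty)$ be unbounded, but bounded on compact sets. Suppose that there are constants $C$ and $C_s$ such that
\[
\psi(x-y)\leq\psi(x)+\psi(y)+C,\qquad|\psi(sx)-N(s)^{1/2}\psi(x)|\leq C_s\qquad(x,y\in V,\ s\in S).
\]
Then there are a non-zero quotient representation $W$ of $V$, a norm on $W$ and $\kappa>0$ such that $\|sw\|^\kappa=N(s)\|w\|^\kappa$ for all $s\in\sS$ and $w\in W$. Over $\Rz$, we have $\kappa\leq2$.
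\end{lemma}

\begin{proof}
The limit $\phi(x)=\lim_kN(z)^{-k/2}\psi(z^kx)$ exists and $\phi-\psi$ is bounded, by comparison with a geometric series. So $\phi$ is non-zero and bounded on compact sets. It is symmetric and subadditive. Since $z$ is central,
\[
\phi(sx)=N(s)^{1/2}\phi(x)\qquad(s\in\sS,\ x\in V).
\]

Decompose $V$ according to the absolute values of the eigenvalues of $z$. The summands are $\sS$-invariant, and $\phi$ is non-zero on one of them. We may therefore assume that all eigenvalues of $z$ have the same absolute value $r$. Choose $x$ with $\phi(x)>0$. Over $\Rz$, the function $\phi$ grows at most linearly, so $N(z)^{k/2}\phi(x)=O(1+k^{\dim V}r^k)$ and $r\geq N(z)^{1/2}$. Over $\Qz_p$, the sequence $z^kx$ must be unbounded, so $r>1$. In both cases $z^{-1}$ is contracting. Define $\kappa>0$ by $r^\kappa=N(z)$. Over $\Rz$, we get $\kappa\leq2$.

If $B$ is a compact neighbourhood of $0$, then $\phi=O(N(z)^{-k/2})$ on $z^{-k}B$. So $\phi$ is continuous at $0$, and hence everywhere. Its zero set $V_0$ is a closed $\sS$-invariant subgroup. Modulo the largest linear subspace it contains, $V_0$ is discrete over $\Rz$ and compact over $\Qz_p$. A discrete subgroup invariant under a contraction is trivial, and so is a compact subgroup invariant under an expansion. Thus $V_0$ is a proper linear subspace.

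On $V/V_0$, the function $\phi$ is positive away from $0$. There is a compact set, not containing $0$, into which every non-zero vector is moved by a power of $z$. It follows that $\{\phi\leq1\}$ is a compact neighbourhood of $0$. It is mapped into itself by every $s\in\sS$ with $N(s)\leq1$. So these $s$ are uniformly bounded as operators on $V/V_0$, and hence on an irreducible quotient $W$ of $V/V_0$.

By Schur's lemma, $z$ is semisimple on $W$, so $\|z^k\|=O(r^k)$ for $k\in\Zz$. Write an arbitrary $s\in\sS$ as $z^ks'$ with $N(z)^{-1}<N(s')\leq1$. This shows $\|s\|=O(N(s)^{1/\kappa})$ on $W$. Starting from any norm $\|\cdot\|_0$, the required norm is $\|w\|=\sup_{s\in\sS}N(s)^{-1/\kappa}\|sw\|_0$.
\end{proof}

\subsection{The additive part}\label{ss:add}
In \S\S\,\ref{ss:add}--\ref{ss:mult} we fix a local cocycle and put $\cK=\cH_X$. For $q\in A\rtimes S$, let $T_q$ be the linear part of $\alpha_q$. This is an isometry of $\cK$ with range $\cH_{qX}$. We have $T_{qq'}=T_qT_{q'}$, and $Q_BT_q=T_qQ_{q^{-1}B}$ for clopen $B\subseteq X$.

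Let $s\in S$, and let $D=\{a_1,\dots,a_l\}$ be a transversal for $A/sA$, so that $l=N(s)$. Consider the bisection
\[
u_{s,D}\colon X_{[l]}\to X,\qquad(x,j)\mapsto a_j+sx,
\]
and the affine map
\[
\Phi_{s,D}\colon\cK\to\cK,\qquad\Phi_{s,D}(\eta)=\alpha_{u_{s,D}}(\eta_1+\dots+\eta_l).
\]
By Lemma~\ref{lem:alpha}(iii), it does not depend on the ordering of $D$. Its linear part is $\sum_{a\in D}T_{(a,s)}$. By Lemma~\ref{lem:Q} the summands have orthogonal ranges, so \emph{the linear part is $N(s)^{1/2}$ times an isometry}.

Up to the order of the sheets, $u_{st,D+sD'}$ is the composition of $u_{s,D}$ with a separated union of $l$ copies of $u_{t,D'}$. So Lemma~\ref{lem:alpha} gives
\begin{equation}\label{e:Phi}
\Phi_{s,D}\Phi_{t,D'}=\Phi_{st,D+sD'}.
\end{equation}
In particular, the maps $\Theta_a=\Phi_{1,\{a\}}$ form an affine isometric action of $A$ on $\cK$.

\begin{proposition}\label{prop:add}
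If $\sigma$ is not resonant at $\infty$, then $\Theta$ has a fixed point.
\end{proposition}

\begin{proof}
Put $\beta(a)=\Theta_a(0)$. By \eqref{e:Phi}, $\Theta_{sa}\Phi_{s,D}=\Phi_{s,D}\Theta_a$. Evaluating at $0$ gives
\[
\big|\,\|\beta(sa)\|-N(s)^{1/2}\|\beta(a)\|\,\big|\leq2\|\Phi_{s,D}(0)\|\qquad(a\in A).
\]
For $x\in\Rz^n$, put $\psi(x)=\|\beta(\lfloor x\rfloor)\|$, where $\lfloor x\rfloor\in A$ is the coordinatewise integer part. We have $\|\beta(a-a')\|\leq\|\beta(a)\|+\|\beta(a')\|$. For fixed $s$, the rounding errors $\lfloor x-y\rfloor-\lfloor x\rfloor+\lfloor y\rfloor$ and $\lfloor sx\rfloor-s\lfloor x\rfloor$ range over finite sets. So $\psi$ satisfies the inequalities of Lemma~\ref{lem:length}. As there is no resonance at $\infty$, it is bounded. Hence $\beta$ is bounded.
\end{proof}

\subsection{The multiplicative part}\label{ss:mult}
Assume that the set $\cF$ of fixed points of $\Theta$ is non-empty. It is an affine space over $\cK^A$, the space of vectors fixed by all $T_a$ with $a\in A$.

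Two bisections $u_{s,D}$ and $u_{s,D'}$ differ by a permutation of sheets and a separated union of translations. By Lemma~\ref{lem:alpha}, the restriction $\Phi_s$ of $\Phi_{s,D}$ to $\cF$ is therefore independent of $D$. As $\Theta_a\Phi_{s,D}=\Phi_{s,a+D}$, it maps $\cF$ into $\cF$. By \eqref{e:Phi}, we obtain an affine action $\Phi$ of $S$ on $\cF$. Let $L_s$ be the linear part of $\Phi_s$, an operator on $\cK^A$.

For an open subgroup $U\subseteq X$, put $E_U=\sum_{B\in X/U}Q_B$. These projections commute with the $T_a$, and we regard them as operators on $\cK^A$. They satisfy
\begin{equation}\label{e:E}
E_UE_{U'}=E_{U\cap U'},\qquad E_{sU}L_s=L_sE_U,\qquad L_s\cK^A=E_{sX}\cK^A.
\end{equation}
The first identity follows from Lemma~\ref{lem:Q}, and the second from $Q_BT_q=T_qQ_{q^{-1}B}$. In the third, the inclusion $\subseteq$ is clear. Conversely, let $\xi\in\cK^A$. Then $T_s^*\xi\in\cK^A$, since $T_aT_s^*=T_s^*T_{sa}$, and
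\[
E_{sX}\xi=\sum_{a\in D}T_aT_sT_s^*\xi=L_s(T_s^*\xi).
\]

\begin{proposition}\label{prop:mult}
If $\sigma$ is resonant at no prime, then $\Phi$ has a fixed point in $\cF$.
\end{proposition}

\begin{proof}
Choose $o\in\cF$ and put $c_s=\Phi_s(o)-o$, so that $c_{st}=c_s+L_sc_t$. For an open subgroup $U\subseteq X$, define
\[
\xi_U=(1-E_U)c_{z^k}\qquad\text{for any $k$ with }z^kX\subseteq U.
\]
This does not depend on $k$, because $1-E_U$ annihilates the range of $L_{z^k}$. If $U'\subseteq U$, then $\xi_U=(1-E_U)\xi_{U'}$. Moreover, the first identity in \eqref{e:E} gives
\begin{equation}\label{e:sub}
\|\xi_U\|\leq\|\xi_{U\cap U'}\|\leq\|\xi_U\|+\|\xi_{U'}\|
\end{equation}
for all $U$ and $U'$. Since $z$ is central, $c_{z^k}+L_{z^k}c_s=c_s+L_sc_{z^k}$. Applying $1-E_{sU}$ for large $k$, we get
\begin{equation}\label{e:xi}
\xi_{sU}=(1-E_{sU})c_s+L_s\xi_U.
\end{equation}

We claim that $\sup_U\|\xi_U\|<\infty$. For a character $\chi$ of $V_f$, put $\psi(\chi)=\|\xi_{X\cap\ker\chi}\|$. This function is locally constant and symmetric, and it is subadditive by \eqref{e:sub}. Let $\sS$ act on characters by $s\chi=\chi\circ s^{-1}$. For $s\in S$, we have
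\[
s(X\cap\ker\chi)=(X\cap\ker s\chi)\cap sX.
\]
So \eqref{e:sub} and \eqref{e:xi} give
\[
|\psi(s\chi)-N(s)^{1/2}\psi(\chi)|\leq\|c_s\|+\|\xi_{sX}\|.
\]
The character group of $V_f$ is the finite product of the dual spaces $V_p^*$. If $\psi$ were unbounded, it would be unbounded on some $V_p^*$. Lemma~\ref{lem:length} would then give a quotient of $V_p^*$ whose dual, with the dual norm, is a resonant subspace of $V_p$. Hence $\psi$ is bounded. Each $X/U$ is a finite quotient of $\Zz^n$, so $U$ is the intersection of $X$ with the kernels of $n$ characters. The claim now follows from \eqref{e:sub}.

As $U$ decreases to $\{0\}$, the vectors $\xi_U$ have orthogonal increments and bounded norms. So they converge to some $\xi\in\cK^A$. The projections $E_U$ decrease to a projection $E$, which commutes with every $L_s$ by \eqref{e:E}. In the limit, \eqref{e:xi} becomes $\xi=(1-E)c_s+L_s\xi$. Equivalently,
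\[
\Phi_s(o+\xi)=o+\xi+Ec_s.
\]
Thus $\cF_0=o+\xi+E\cK^A$ is invariant under $\Phi$. Since $E\leq E_{zX}$, the operator $L_z$ maps $E\cK^A$ onto itself. So $\Phi_z$ is a bijection of $\cF_0$ which multiplies distances by $N(z)^{1/2}>1$. It therefore has a unique fixed point in $\cF_0$. Every $\Phi_s$ commutes with $\Phi_z$, and hence fixes this point.
\end{proof}

\begin{corollary}\label{cor:inner}
If $\sigma$ is resonant at no place, then every local cocycle for $\cG_\sigma$ is inner.
\end{corollary}

\begin{proof}
By Propositions~\ref{prop:add} and~\ref{prop:mult}, there is $\eta$ such that $u_{s,D}\in\cZ(\eta)$ for all $s$ and $D$. Call a bisection $v$ \emph{elementary} if it has source $X_{[l]}$ and is of the form $(x,j)\mapsto(a_j+s_jx,\,i_j)$ with $(a_j,s_j)\in A\rtimes S$. As in the proof of Lemma~\ref{lem:groupoid}, every bisection is of the form $v'v^{-1}$ with $v$ and $v'$ elementary. So it suffices to show that an elementary $v$ lies in $\cZ(\eta)$. Using separated unions, we may assume that all $i_j$ equal $1$.

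Choose $k$ such that $t_j=s_j^{-1}z^k\in S$ for all $j$. Let $w$ be a separated union of copies of bisections $u_{t_j,D_j}$, where the $j$-th copy has range $X_j$. Then $w\in\cZ(\eta)$. The bisection $vw$ maps the sheets of its source onto disjoint cosets of $z^kX$, by maps of the form $x\mapsto a+z^kx$. Up to a permutation of sheets, it is therefore a restriction of some $u_{z^k,D}$. Hence $v=(vw)w^{-1}\in\cZ(\eta)$.
\end{proof}

\subsection{Actions from resonance}

\begin{proposition}\label{prop:infty}
If $\sigma$ is resonant at $\infty$, then there is a conditionally negative definite function on $\bm F(\cG_\sigma)$ which is unbounded on $\bm D(\cG_\sigma)$.
\end{proposition}

\begin{proof}
Let $\ell\colon\Rz^n\to W$ and $\kappa\leq2$ witness the resonance. The operators $N(s)^{-1/\kappa}s$ form a bounded group on $W$, so we may take the norm to be Euclidean. Let $\sA\rtimes\sS$ act on $W$ by $(a,s)w=\ell(a)+sw$. For $g\in\bm F(\cG_\sigma)$, let $c(g,x)\in\sA\rtimes\sS$ be the germ of $g$ at $x$. Then $\bm F(\cG_\sigma)$ acts on the locally constant functions $f\colon X\to W$ by
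\[
(g\cdot f)(gx)=c(g,x)f(x).
\]
A germ with linear part $s$ multiplies $\|f-f'\|^\kappa$ by $N(s)$ and the measure $\mu$ by $N(s)^{-1}$. So the kernel $\int_X\|f-f'\|^\kappa\,d\mu$ is invariant. By (T2), the function
\[
\Psi(g)=\int_X\|g\cdot0\|^\kappa\,d\mu
\]
is conditionally negative definite. If $u\colon B_0\to B_1$ is translation by $a$, then $\Psi(g_u)\geq\mu(B_0)\|\ell(a)\|^\kappa$. Here $a$ ranges over a coset of the lattice $z^2A$, on which $\ell$ is unbounded.
\end{proof}

\begin{proposition}\label{prop:p}
The same conclusion holds if $\sigma$ is resonant at a prime $p$.
\end{proposition}

\begin{proof}
Let $W\subseteq\Qz_p^n$ and $\kappa$ witness the resonance. Since $z$ contracts $W$, we have $W\subseteq V_p$. Replacing the norm by $\sup_sN(s)^{1/\kappa}\|sw\|_{\max}$, we may assume that it is ultrametric. As $N(s)^{-\dim W/\kappa}=|\det(s|_W)|_p\in p^\Zz$, there are $\theta>1$ and a homomorphism $\nu\colon\sS\to\Zz$ with $N(s)=\theta^{\nu(s)}$. The compact subgroups
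\[
W_j=\{w\in W:\|w\|^\kappa\leq\theta^{-j}\}
\]
are non-zero, shrink to $\{0\}$ and satisfy $sW_j=W_{j+\nu(s)}$. Fix $j_0$ with $W_{j_0}\subseteq z^2X$.

The group $\bm F(\cG_\sigma)$ acts on the space of compact subsets of $X$. For $j\geq j_0$ and clopen $B\subseteq X$, let $\lambda_j^B$ be the measure on this space obtained by pushing $\theta^j\mu|_B$ forward under $x\mapsto x+W_j$. Put $\lambda=\sum_{j\geq j_0}\lambda_j^X$. This measure is $\sigma$-finite.

Let $g\in\bm F(\cG_\sigma)$. Partition $X$ into finitely many clopen sets $C_i$ on which $g$ is affine, say with linear part $s_i$. For large $j$, each $C_i$ is a union of cosets of $W_j$. As $g_*(\mu|_{C_i})=N(s_i)\,\mu|_{gC_i}$, we then have
\[
g_*\lambda_j^{C_i}=\lambda_{j+\nu(s_i)}^{gC_i}.
\]
So $g_*\lambda$ and $\lambda$ differ by a finite signed measure. Its total variation $\Psi(g)$ is an $L^1$-distance between densities with respect to a measure dominating the countably many translates of $\lambda$. Hence $\Psi$ is conditionally negative definite by (T2).

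Given $j\geq j_0$, choose an open subgroup $U\subseteq z^2X$ with $W_j\not\subseteq U$. In each coset of $U+W_j$ contained in $B_0$, choose one coset of $U$, and let $C$ be the union of the chosen cosets. For $x\in B_0$, the set $x+W_j$ meets both $C$ and $B_0\setminus C$. Let $u$ be a translation from $C$ into $B_1$. Then $g_u(x+W_j)$ meets both $B_1$ and $B_0$ for all $x\in B_0$. But $\lambda$ is concentrated on sets contained in a single coset of $z^2X$. Hence $\Psi(g_u)\geq\theta^j\mu(B_0)$, and $j$ was arbitrary.
\end{proof}

\subsection{Conclusion and consequences}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose that $\bm D(\cG_\sigma)$ has property (T). By (T1) and Lemma~\ref{lem:groupoid}, $\sS$ is finitely generated. By (T1) and Propositions~\ref{prop:infty} and~\ref{prop:p}, there is no resonance.

Conversely, suppose that $\sS$ is finitely generated and that there is no resonance. By Lemma~\ref{lem:groupoid}, Corollary~\ref{cor:inner} and Theorem~\ref{thm:criterion}, $\Gamma_{[m]}$ has property (T) for all large $m$. For $m=N(z)^k$, the bisection $u_{z^k,D}$ conjugates $\Gamma_{[m]}$ onto $\bm A(\cG_\sigma)=\bm D(\cG_\sigma)$.
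\end{proof}

\begin{remark}
The functions $\Psi$ above are defined on all of $\bm F(\cG_\sigma)$. So $\bm F(\cG_\sigma)$ has property (T) if and only if $\bm D(\cG_\sigma)$ has property (T) and is of finite index.
\end{remark}

\begin{lemma}\label{lem:eigen}
Suppose that $\sigma$ is resonant at $p\leq\infty$, and let $\mathscr T\subseteq\sS$ be an Abelian subgroup. Then $\mathscr T$ has a joint eigenvalue $\chi\colon\mathscr T\to\overline{\Qz}_p^{\,*}$ on $\Qz^n$ such that
\[
N(s)=|\chi(s)|_p^{\,\kappa}\qquad(s\in\mathscr T),
\]
where $\kappa<0$ if $p<\infty$ and $0<\kappa\leq2$ if $p=\infty$. If $\sS$ is Abelian, then conversely such an eigenvalue of $\sS$ gives a resonance at $p$.
\end{lemma}

\begin{proof}
If $s$ multiplies a norm on $W$ by a constant, then all its eigenvalues on $W$ have this constant as their absolute value. So any joint eigenvalue of $\mathscr T$ on $W$ will do. If $\sS$ is Abelian, then the field generated over $\Qz_p$ by the values of $\chi$ occurs both as a subrepresentation and as a quotient of $\Qz_p^n$. Its absolute value is the required norm.
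\end{proof}

\begin{example}[Adding scalars]
Let $S=M\Lambda$, where $M\subseteq\Zz_{>0}$ is a non-trivial finitely generated monoid of scalars and $\Lambda\subseteq\SL_n(\Zz)$ is a finitely generated group, as in \cite[\S\,4.3]{BL2}. A resonance at a prime $p$ makes the $p$-adic valuation injective on $\langle M\rangle$, so that $\langle M\rangle$ is cyclic. Conversely, if $\langle M\rangle$ is cyclic, then $\Qz_p^n$ with the maximum norm is resonant for every $p$ dividing an element of $M$. A resonance at $\infty$ forces $\kappa=n$.

Hence for $n\geq3$, the group $\bm D(\cG_\sigma)$ has property (T) if and only if $\langle M\rangle$ is not cyclic, whatever $\Lambda$ is. For $n\leq2$ and trivial $\Lambda$, it never has property (T).
\end{example}

\begin{example}[Rank is not enough]
The monoid generated by $\mathrm{diag}(2,1)$ and $\mathrm{diag}(1,2)$ has no resonance, so it gives a Kazhdan group. The monoid generated by $\mathrm{diag}(2,1,2)$ and $\mathrm{diag}(1,2,2)$ also has rank two. It is resonant at $2$ along the third coordinate, so its group is not Kazhdan.
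\end{example}

\section{Algebraic actions from rings}

Let $K$, $R$ and $\cP$ be as in the introduction, and let $d\geq1$. Let the monoid $\M_d(R)\cap\GL_d(R_\cP)$ act on the additive group of $\M_d(R)$ by left multiplication. A generator $z$ of a principal power of $\prod_{\p\in\cP}\p$ satisfies \eqref{Z}, and the action is exact. The group $\sS=\GL_d(R_\cP)$ is finitely generated \cite[Theorem~5.11]{PR}. Denote the groupoid of this action by $\cG^d_{K,\cP}$. Thus $\cG^1_{K,\cP}=\cG_{K,\cP}$.

\begin{theorem}\label{thm:NT}
The group $\bm D(\cG_{K,\cP})$ has property \textup{(T)} if and only if $\#\cP\geq2$ and $K$ has at least two Archimedean places. For $d\geq2$, the group $\bm D(\cG^d_{K,\cP})$ always has property \textup{(T)}.
\end{theorem}

\begin{proof}
Let $d=1$. Then $N(s)=|N_{K/\Qz}(s)|$, and the joint eigenvalues are the embeddings of $K$. By Lemma~\ref{lem:eigen}, a resonance amounts to a place $v$ of $K$ with $N(s)=|s|_v^\kappa$ on $R_\cP^*$, for $\kappa$ in the appropriate range. Here $|\cdot|_v$ extends the usual absolute value of $\Qz$ at the place below $v$.

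Let $v$ be finite. If $\cP$ contains a prime $\p\neq v$, then a generator of a power of $\p$ violates the identity. If $\cP=\{v\}$, the identity holds.

Let $v$ be Archimedean. The identity forces $|u|_v=1$ for all $u\in R^*$. By Dirichlet's unit theorem, this is impossible if $K$ has another Archimedean place. If $K$ has no other, the identity holds with $\kappa=[K:\Qz]\leq2$. So Theorem~\ref{thm:A} gives the first claim.

For $d\geq2$, apply Lemma~\ref{lem:eigen} to the diagonal subgroup. Each joint eigenvalue depends on a single diagonal entry. The diagonal matrix $s$ with $1$ in that entry and $z$ in the others has $\chi(s)=1$ and $N(s)>1$. So there is no resonance.
\end{proof}

\begin{corollary}\label{cor:union}
If $K$ is neither $\Qz$ nor imaginary quadratic, then $\bm D(\cG_K)$ is a directed union of simple Kazhdan groups. Otherwise, the translation $x\mapsto x+2$ is an element of $\bm D(\cG_K)$ which lies in no Kazhdan subgroup.
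\end{corollary}

\begin{proof}
An element of $\bm F(\cG_{K,\cP})$ is given by finitely many affine maps on clopen subsets of $\prod_{\p\in\cP}R_\p$. These maps act bijectively on $\prod_{\p\notin\cP}R_\p$. On the preimages of the clopen sets, they therefore define an element of $\bm F(\cG_K)$. In this way $\bm F(\cG_K)$ is the directed union of the groups $\bm F(\cG_{K,\cP})$, and the same holds for the commutator subgroups. The first claim now follows from Theorem~\ref{thm:NT}.

Translation by $2$ is the commutator of $x\mapsto x+1$ and $x\mapsto-x$. A Kazhdan subgroup containing it is finitely generated, so it lies in some $\bm F(\cG_{K,\cP})$. If $K$ has only one Archimedean place, then the function $\Psi$ of Proposition~\ref{prop:infty} is unbounded on the powers of this translation. This contradicts (T1).
\end{proof}

\begin{corollary}\label{cor:NU}
For a number field $K$, let $\cP$ be the set of primes above $2$, and put $G_K=\bm D(\cG^2_{K,\cP})$. Then $G_K$ is an infinite, finitely generated, simple group with property \textup{(T)}. Moreover, $G_{K_1}\cong G_{K_2}$ if and only if $K_1\cong K_2$.
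\end{corollary}

\begin{proof}
The first claim follows from Theorem~\ref{thm:NT} and \S\,\ref{ss:full}. An isomorphism $G_{K_1}\cong G_{K_2}$ gives an isomorphism of the groupoids by \cite[Theorem~3.10]{Mat}.

We now use the rigidity theorem of \cite[\S\,5.3]{BL2}. It concerns multiplication actions on orders in semisimple $\Qz$-algebras, by monoids which span a subgroup of finite index and contain an integer other than $0$ and $1$. It states that if the groupoids of two such actions are isomorphic, then so are the algebras. Our monoids contain $2$. They also contain the elementary matrices, so their span, which is a ring, is all of $\M_2(R_i)$. Hence $\M_2(K_1)\cong\M_2(K_2)$, and comparing centres gives $K_1\cong K_2$. The converse is clear.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

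\bibitem{BKT} C. Bruce, Y. Kubota and T. Takeishi, \emph{Groupoid homology and K-theory for algebraic actions from number theory}, arXiv:2407.01952.

\bibitem{BL1} C. Bruce and X. Li, \emph{Algebraic actions I. C*-algebras and groupoids}, J. Funct. Anal. 286 (2024).

\bibitem{BL2} C. Bruce and X. Li, \emph{Algebraic actions II. Groupoid rigidity}, arXiv preprint, January 2023.

\bibitem{BT} C. Bruce and T. Takeishi, \emph{Every countable group is the outer automorphism group of a topological full group}, arXiv:2612.03189.

\bibitem{Far} D. Farley, \emph{Proper isometric actions of Thompson's groups on Hilbert space}, Int. Math. Res. Not. (2003), no.~45, 2409--2414.

\bibitem{FSS} F. Fournier-Facio, R. Sauer and E. Schesler, \emph{Higher Brin--Thompson groups are Kazhdan}, arXiv:2610.09524.

\bibitem{KKN} M. Kaluba, D. Kielak and P. W. Nowak, \emph{On property (T) for $\mathrm{Aut}(F_n)$ and $\SL_n(\Zz)$}, Ann. of Math. 193 (2021), 539--562.

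\bibitem{Mat} H. Matui, \emph{Topological full groups of one-sided shifts of finite type}, J. Reine Angew. Math. 705 (2015), 35--84.

\bibitem{Nek} V. Nekrashevych, \emph{Simple groups of dynamical origin}, Ergodic Theory Dynam. Systems 39 (2019), 707--732.

\bibitem{Nit} M. Nitsche, \emph{A human property (T) proof for high-rank $\mathrm{Aut}(F_n)$}, arXiv:2312.13917.

\bibitem{Ols} G. Olshanski, \emph{Unitary representations of the infinite symmetric group: a semigroup approach}, in: Representations of Lie groups and Lie algebras, Akad\'emiai Kiad\'o, Budapest, 1985, 181--197.

\bibitem{Oza} N. Ozawa, \emph{A functional analysis proof of Gromov's polynomial growth theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 549--556.

\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Sha} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. 141 (2000), 1--54.

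\end{thebibliography}

\end{document}
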